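\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{{\rm G}}
\newcommand{\HH}{{\rm H}}
\newcommand{\bb}{{\rm b}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Higher order geometric inequalities via a comparison principle for capillary gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

The mass transport approach to sharp inequalities and to rates of convergence rests on displacement convexity. This property fails for the Dirichlet energy and for its fractional versions $\|(-\Delta)^{s/2}\rho\|_2^2$. We prove that for all $0<s\le 1$, and in every dimension, these energies are nevertheless convex once the optimal plan is replaced by another coupling. The comparison principle of Agueh, Ghoussoub and Kang thereby extends to gases whose energy depends on derivatives of the density. It yields sharp Sobolev inequalities of order $1+2s$ together with extremals, and sharp inequalities of logarithmic Sobolev and Talagrand type for every uniformly convex confinement. It also gives the optimal rate at which gradient flow solutions of the fractional thin film equation become self-similar. The main tool is a concavity maximum principle for $(-\Delta)^s$.

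\tableofcontents

\section{Introduction}

McCann \cite{McCann} found three kinds of energies that are convex along optimal transport: internal, potential and interaction energies. Agueh, Ghoussoub and Kang \cite{AGK} condensed this convexity into one inequality between two states of a gas. From it they read off the sharp Sobolev and Gagliardo--Nirenberg inequalities (see also \cite{CNV}), the logarithmic Sobolev and Talagrand inequalities \cite{OV}, and the convergence rates of \cite{CMV}. Whether the theory reaches other useful functionals is a long-standing question \cite[Chapter 5]{Villani}.

The most natural candidates are the surface, or capillary, energies. Their Wasserstein gradient flows are the thin film equation with linear mobility ($s=1$) and its fractional versions ($0<s<1$),
\begin{equation}\label{TF}
\partial_t\rho={\rm div}\,\big(\rho\,\nabla(-\Delta)^s\rho\big).
\end{equation}
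These energies are not displacement convex, even on the line. For $s=1$ see Carrillo--Slep\v cev \cite{CS}. For $s<1$, let two distant bumps move apart: this is a geodesic, and the energy is strictly concave along it.

For $s=1$, sharp rates for (\ref{TF}) were nonetheless obtained by Carrillo--Toscani \cite{CT} on the line and by Matthes--McCann--Savar\'e \cite{MMS} in all dimensions. Their method expresses the energy through the dissipation of a displacement convex entropy. This ties it to $s=1$ and to the harmonic potential produced by self-similar variables. For $s<1$, Segatti and V\'azquez \cite{SV} constructed weak solutions and explicit self-similar ones, and proved convergence under additional assumptions. Lisini \cite{Lisini} constructed solutions by minimizing movements. To our knowledge, the sharp rate was not known in any dimension.

We show that capillary energies do belong to the transport theory, provided the plan is no longer required to be optimal. The setting is as follows. Fix $n\ge1$ and $0<s\le1$, and put
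\[
L=(-\Delta)^s,\qquad [u]_s^2=\int|(-\Delta)^{s/2}u|^2\,dx,\qquad \kappa=1+2s,\qquad N=n+2s .
\]
The internal energy is given by $F\in C^1([0,\infty))$, where
\begin{equation}\label{F}
F(0)=F'(0)=0,\qquad F'\ge 0,\qquad g\mapsto F'(g^{\kappa})\ \mbox{ is convex}.
\end{equation}
Thus $F'$ is non-decreasing. Examples are $F=0$ and $F(x)=x^m$ with $m\ge1+1/\kappa$. The pressure is $P_F(x)=xF'(x)-F(x)$. The confinement $V$ and the even interaction potential $W$ are $C^2$, with $D^2V\ge\lambda I$ and $D^2W\ge\nu I$. We set
\[
\G(\rho)=\frac12[\rho]_s^2+\int F(\rho)\,dx,\qquad
\HH_V(\rho)=\G(\rho)+\int V\rho\,dx+\frac12\int(W\star\rho)\rho\,dx,
\]
and $\HH_V(\rho_0|\rho_1)=\HH_V(\rho_0)-\HH_V(\rho_1)$. A probability measure with $\G<\infty$ has a density in $H^s(\R^n)$. We write $\bb(\rho)$ for the barycentre, $W_2$ for the Wasserstein distance, and ${\cal P}_2$ for the probability measures with finite second moment. If $\pi$ is a coupling, $\pi_t$ is its image under $(x,y)\mapsto(1-t)x+ty$. A {\it Young function} is a convex, superlinear $C^1$ function $c$, and $c^*$ is its Legendre transform.

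A bounded, compactly supported probability density $\rho\in H^s$ is called {\it regular}, with {\it chemical potential} $\xi\in C^1(\R^n)$, if
\begin{equation}\label{reg}
\G(\rho')\ge\G(\rho)+\int\xi\,(\rho'-\rho)\,dx
\end{equation}
for all compactly supported probability densities $\rho'$. Since $\G$ is convex in the ordinary sense, one can take $\xi=L\rho+F'(\rho)$ whenever this function is $C^1$. The definition also admits equilibria, which are not smooth at the edge of their support. The {\it entropy production} of a regular density is
\[
I_2(\rho)=\int\rho\,|\nabla\psi|^2dx,\qquad \psi=\xi+V+W\star\rho .
\]

Section \ref{s2} contains the main result.

\medskip\noindent{\bf Convexity of the capillary energy:} any two probability densities have, for each $t\in(0,1)$, a coupling $\pi$ such that
\[
\G(\pi_t)\le(1-t)\G(\rho_0)+t\,\G(\rho_1).
\]

\noindent{\bf Comparison principle for capillary gases:} if $\lambda+\nu\ge0$, $\rho_0$ is regular and $\rho_1$ has compact support, then for every Young function $c$,
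\begin{multline}\label{CP}
\HH_{V+c}(\rho_0|\rho_1)+\frac{\lambda+\nu}{2}W_2^2(\rho_0,\rho_1)-\frac\nu2|\bb(\rho_0)-\bb(\rho_1)|^2\\
\le\int\rho_0\big[c+x\cdot\nabla\psi+c^*(-\nabla\psi)\big]dx .
\end{multline}

In section \ref{s3} we take $V=W=0$. For every $1<p<\infty$, we obtain the best constant and an extremal in the following inequality.

\medskip\noindent{\bf Sobolev inequality of order $1+2s$:}
\[
[\rho]_s^{2+2/N}\le C\Big(\int\rho\,|\nabla(-\Delta)^s\rho|^p\,dx\Big)^{1/p}.
\]

In section \ref{s4} we take $\lambda>0$ and $W$ convex, and let $\rho_V$ be the equilibrium.

\medskip\noindent{\bf Logarithmic Sobolev and Talagrand inequalities:}
\[
\HH_V(\rho_0|\rho_1)\le\frac1{2\lambda}I_2(\rho_0),\qquad \frac\lambda2W_2^2(\rho,\rho_V)\le\HH_V(\rho|\rho_V).
\]

In section \ref{s5} we deduce that the relative energy decays like $e^{-2\lambda t}$ along the gradient flow. For (\ref{TF}), with self-similar solution ${\cal B}$, we find:

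\medskip\noindent{\bf Optimal rate for the fractional thin film equation:}
\[
\|\rho(t)-{\cal B}(t)\|_{L^1}\le C(1+t)^{-1/(n+2+2s)} .
\]

Section \ref{s6} gives the energy--entropy production duality, and shows that equilibrium drops in a convex potential have convex support.

The proof borrows several ideas. The link between Pr\'ekopa--Leindler inequalities and convexity along couplings is classical for the entropy \cite{McCann,BL,GRST}. Brascamp and Lieb \cite{BrL} proved such an inequality for Schr\"odinger ground state energies. For $s=1$, our Proposition \ref{conc} is an obstacle version of the concavity principles of Korevaar \cite{Kor}, Kennington \cite{Ken}, Borell \cite{Bor} and Salani \cite{Sal}. The nonlocal concavity results known to us use an extension to a half-space \cite{NR,Kul}. See \cite{Akman,CL} for recent Brunn--Minkowski inequalities for capacities. We use no extension. Instead we write $Lu$ as an integral of lengths of rays under the graph of $u^{1/\kappa}$. Reducing an inequality to rays is a familiar device in convex geometry \cite{Ball}.

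Three limitations should be stated. Since our coupling is not optimal, we obtain neither an HWI inequality nor contraction of the flow. Condition (\ref{F}) excludes $F(x)=x\ln x$. Finally, the dynamical results concern minimizing movements, not arbitrary weak solutions.

\section{Basic inequality between two configurations of a capillary gas}\label{s2}

\begin{theorem}\label{main}
Let $0<s\le1$ and let $F$ satisfy (\ref{F}). Let $\rho_0,\rho_1$ be probability densities on $\R^n$ with $\G(\rho_i)<\infty$, and let $0<t<1$. Then there is a coupling $\pi$ of $\rho_0$ and $\rho_1$ such that
\begin{equation}\label{conv}
\G(\pi_t)\le(1-t)\G(\rho_0)+t\,\G(\rho_1).
\end{equation}
\end{theorem}

\begin{theorem}\label{comp}
Let $\rho_0$ be regular, let $\psi=\xi+V+W\star\rho_0$, and let $\rho_1$ be a compactly supported probability density with $\G(\rho_1)<\infty$. Then some coupling $\pi$ of $\rho_0$ and $\rho_1$ satisfies
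\begin{multline}\label{tan}
\HH_V(\rho_0|\rho_1)+\frac{\lambda+\nu}2\int|x-y|^2d\pi-\frac\nu2|\bb(\rho_0)-\bb(\rho_1)|^2\\
\le\int\nabla\psi(x)\cdot(x-y)\,d\pi .
\end{multline}
If $\lambda+\nu\ge0$, then (\ref{CP}) holds for every Young function $c$. It is an equality when $\rho_0=\rho_1$ and $\nabla(\psi+c)=0$ on the support of $\rho_0$. Moreover,
\begin{equation}\label{vir}
\int\rho_0\,x\cdot\nabla\xi\,dx=-\frac N2[\rho_0]_s^2-n\int P_F(\rho_0)\,dx .
\end{equation}
\end{theorem}

We shall use the following standard facts.
\begin{itemize}
\item For $s<1$ and $u$ smooth and bounded,
\[
-Lu(x)=C_{n,s}\,{\rm p.v.}\!\int\frac{u(x+h)-u(x)}{|h|^{n+2s}}\,dh,\qquad C_{n,s}>0.
\]
\item The bilinear form of $[\cdot]_s^2$ satisfies $\langle v^+,v^-\rangle_s\le0$ for $v\in H^s$.
\item $\G$ is convex, is narrowly lower semicontinuous on probability measures, and does not increase under mollification.
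\item For non-empty compact sets $A,B\subset\R$, $|(1-t)A+tB|\ge(1-t)|A|+t|B|$.
\item (Pr\'ekopa--Leindler) If $f,f_0,f_1\geq 0$ and $f((1-t)x+ty)\ge f_0(x)^{1-t}f_1(y)^t$ for all $x,y$, then $\int f\ge(\int f_0)^{1-t}(\int f_1)^t$.
\end{itemize}
Below, $\eta_\delta$ is an even smooth mollifier supported in the ball $B_\delta$.

\subsection{A concavity principle for the fractional Laplacian}

Everything rests on the next lemma.

\begin{lemma}\label{ray}
Let $v_0,v_1,w$ be smooth and bounded on $\R^n$, with $w\ge0$, and let $K_i=\{v_i\ge0\}$. Suppose that
\begin{equation}\label{touch}
w((1-t)x+ty)^{1/\kappa}\ge(1-t)v_0(x)^{1/\kappa}+t\,v_1(y)^{1/\kappa}\quad\mbox{on }K_0\times K_1 .
\end{equation}
Suppose that equality holds at $(x_0,y_0)\in K_0\times K_1$, and that $w(z_0)>0$ at the point $z_0=(1-t)x_0+ty_0$. Then
\[
Lw(z_0)\le(1-t)Lv_0(x_0)+t\,Lv_1(y_0).
\]
\end{lemma}

\proof After translations, $x_0=y_0=z_0=0$. Put $g=w^{1/\kappa}$ and $g_i=(v_i^+)^{1/\kappa}$. For a bounded continuous $f\ge0$, a unit vector $e$ and a slope $a>0$, define
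\[
E_f=\{r\ge0:\ f(re)\ge ar\},\qquad d_f(e,a)=|E_f|-\frac{f(0)}a .
\]
The sets $E_{g_i}$ are compact and contain $0$, and $re\in K_i$ for all $r\in E_{g_i}$. So (\ref{touch}) gives $(1-t)E_{g_0}+tE_{g_1}\subset E_g$. Since $g(0)=(1-t)g_0(0)+tg_1(0)$, the one-dimensional Brunn--Minkowski inequality yields
\begin{equation}\label{d}
d_g(e,a)\ge(1-t)\,d_{g_0}(e,a)+t\,d_{g_1}(e,a)\qquad\mbox{for all }e,\ a .
\end{equation}
It remains to recover $L(f^\kappa)(0)$ from $d_f$, where $f$ is one of $g,g_0,g_1$.

\smallskip\noindent{\it Case $s<1$.} By Fubini's theorem, for $A>0$,
\begin{align*}
D_f(e,A)&:=\int_0^A\kappa a^{\kappa-1}d_f(e,a)\,da\\
&=\int_0^\infty\frac{\min(f(re),Ar)^\kappa-\min(f(0),Ar)^\kappa}{r^{1+2s}}\,dr .
\end{align*}
All terms are finite because $\kappa>1$.

Assume first $f(0)>0$. Then $f$ is smooth near $0$, so $|f(h)-f(0)|\le M|h|$ on $\R^n$ for some $M$. Let $A>2M$ and $r_\pm=f(0)/(A\mp M)$. The numerator vanishes for $r<r_-$ and equals $f(re)^\kappa-f(0)^\kappa$ for $r>r_+$. The interval $[r_-,r_+]$ has length $O(A^{-2})$, and on it the integrand is $O(r^{-2s})=O(A^{2s})$. Its contribution therefore tends to $0$, uniformly in $e$, and
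\[
\lim_{A\to\infty}\int_{S^{n-1}}D_f(e,A)\,de={\rm p.v.}\!\int\frac{f(h)^\kappa-f(0)^\kappa}{|h|^{n+2s}}\,dh .
\]
If $f(0)=0$, the same formula holds in $[0,\infty]$ by monotone convergence.

For $f=g$ the right side equals $-Lw(0)/C_{n,s}$. For $f=g_i$ it is at least $-Lv_i(0)/C_{n,s}$, since $v_i^+\ge v_i$ with equality at $0$. Integrating (\ref{d}) concludes this case.

\smallskip\noindent{\it Case $s=1$, so that $\kappa=3$.} If $f(0)>0$ and $a$ is large, then $E_f=[0,\ell]$ with $f(\ell e)=a\ell$. With primes denoting derivatives at $0$ in the direction $e$, we find
\[
\ell=\frac{f(0)}a+\frac{(f^2)'}{2a^2}+\frac{(f^3)''}{6a^3}+o(a^{-3}).
\]
Hence $3a^3[d_f(e,a)+d_f(-e,a)]\to\partial_{ee}(f^3)(0)$ as $a\to\infty$.

If instead $g_0(0)=0$, then $d_{g_0}\ge0$. In that case (\ref{touch}) with $y=0$ gives $(1-t)g_0(x)\le g((1-t)x)-g(0)\le M|x|$ on $K_0$. Thus $v_0(x)\le C|x|^3$ everywhere, and $\partial_{ee}v_0(0)\le0$. The same applies to $g_1$.

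In all cases (\ref{d}) gives $\partial_{ee}w(0)\ge(1-t)\partial_{ee}v_0(0)+t\,\partial_{ee}v_1(0)$. Sum over an orthonormal basis. \qed

We next record some facts about an obstacle problem. Call $U:\R^n\to\R$ {\it confining} if it is continuous and tends to $+\infty$ at infinity.

Fix $0\le\beta\in C_c^\infty$ with $\beta\ge1$ and $L\beta\ge1$ on $B_1$. A suitable multiple of a dilated bump with a non-degenerate maximum at $0$ will do. For $R\ge1$ put $\beta_R(x)=R^{2s}\beta(x/R)$. Then $\beta_R\ge1$ and $L\beta_R\ge1$ on $B_R$, while $L\beta_R\ge-C_0$ everywhere, with $C_0$ independent of $R$.

\begin{lemma}\label{obs}
Let $U$ be confining. Then $J(u)=\G(u)+\int Uu$ has a unique minimizer $u_U$ among non-negative $u\in L^1\cap H^s$. It is continuous and compactly supported. In the sense of distributions,
\begin{equation}\label{EL}
Lu_U+F'(u_U)+U\ge0\ \mbox{ on }\R^n,\quad\mbox{with equality on }\{u_U>0\}.
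\end{equation}
If $u_U$ is supported in $B_R$ and $U'$ is confining, then
\begin{equation}\label{stab}
u_U\le u_{U'}+\beta_R\,\sup_{B_R}\,(U'-U)^+ .
\end{equation}
\end{lemma}

\proof Choose $a>\sup U^-$, and then $R$ such that $U\ge aC_0$ outside $B_R$. The function $\bar u=a\beta_R$ satisfies $L\bar u+U\ge0$. Given $u$, let $\varphi=(u-\bar u)^+$, so that $u=\min(u,\bar u)+\varphi$. Since $\langle\min(u,\bar u),\varphi\rangle_s\ge\langle\bar u,\varphi\rangle_s$ and $F$ is non-decreasing,
\[
J(u)\ge J(\min(u,\bar u))+\int(L\bar u+U)\varphi\ge J(\min(u,\bar u)).
\]
So it suffices to minimize over $0\le u\le\bar u$, where the direct method applies. Uniqueness follows from strict convexity.

For (\ref{stab}), write $u=u_U$ and $u'=u_{U'}$. Let $k$ be the supremum in (\ref{stab}), and put $\varphi=(u-u'-k\beta_R)^+\le u$. Varying $u$ in the direction $-\varphi$ and $u'$ in the direction $\varphi$ gives
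\[
\langle u-u',\varphi\rangle_s+\int\big(F'(u)-F'(u')+U-U'\big)\varphi\le0 .
\]
As $F'(u)\ge F'(u')$ where $\varphi>0$, we get
\[
[\varphi]_s^2\le\langle u-u'-k\beta_R,\varphi\rangle_s\le\int(U'-U-kL\beta_R)\varphi\le0 .
\]
Hence $\varphi=0$. Applied to translates of $U$, (\ref{stab}) shows that $u_U$ is uniformly continuous. Finally, (\ref{EL}) is the Euler--Lagrange condition. \qed

\begin{proposition}\label{conc}
Let $U_0,U_1,U$ be confining, and assume that
\begin{equation}\label{U}
U((1-t)x+ty)\le(1-t)U_0(x)+tU_1(y)\quad\mbox{for all }x,y .
\end{equation}
Let $u_0,u_1,u$ be the corresponding minimizers. Whenever $u_0(x)>0$ and $u_1(y)>0$,
\[
u((1-t)x+ty)^{1/\kappa}\ge(1-t)u_0(x)^{1/\kappa}+t\,u_1(y)^{1/\kappa}.
\]
\end{proposition}

\proof We may assume that neither $u_i$ vanishes identically. Let $B_{R-1}$ contain their supports, and fix $\varepsilon>0$. For small $\delta$, choose $\omega(\delta)$ tending to $0$ with $\delta$ and strictly larger than the oscillation of $u_0$ and $u_1$ on every ball of radius $\delta$. Set
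\[
v=u\star\eta_\delta,\qquad v_i=u_i\star\eta_\delta-\omega(\delta),\qquad K_i=\{v_i\ge0\}.
\]
The sets $K_i\subset B_R$ are compact and non-empty. If $x\in K_i$, then $u_i>0$ on the closed ball of radius $\delta$ about $x$. We may therefore mollify (\ref{EL}) and use uniform continuity. For $\delta$ small enough,
\begin{equation}\label{subsup}
Lv+F'(v)+U\ge-\varepsilon\ \mbox{ on }B_R,\qquad Lv_i+F'(v_i)+U_i\le\varepsilon\ \mbox{ on }K_i .
\end{equation}

Let $k\ge0$ be the least number for which $w=v+k\beta_R$ satisfies (\ref{touch}). Suppose $k>0$. Then equality holds at some $(x_0,y_0)$, and $w(z_0)>0$. By (\ref{F}),
\[
F'(v(z_0))\le F'(w(z_0))\le(1-t)F'(v_0(x_0))+tF'(v_1(y_0)).
\]
Combine this with Lemma \ref{ray}, (\ref{U}) and (\ref{subsup}):
\[
k-\varepsilon\le\big(Lw+F'(v)+U\big)(z_0)\le\varepsilon .
\]
Thus $k\le2\varepsilon$ in every case. Points where $u_i>0$ belong to $K_i$ for small $\delta$. Let $\delta\to0$ and then $\varepsilon\to0$. \qed

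\subsection{A Pr\'ekopa--Leindler inequality for the capillary energy}

For confining $U$, let $E(U)$ be the infimum of $\G(\rho)+\int U\rho$ over probability densities.

\begin{proposition}\label{PL}
The infimum $E(U)$ is attained by a unique density, which equals $u_{U-K}$ for some $K\in\R$. If $U_0,U_1,U$ are confining and satisfy (\ref{U}), then
\[
E(U)\le(1-t)E(U_0)+tE(U_1).
\]
\end{proposition}

\proof Let $m(K)=\int u_{U-K}$. The barrier of Lemma \ref{obs} is locally uniform in $K$, so (\ref{stab}) shows that $m$ is continuous. It vanishes for $K\le\min U$. It tends to $\infty$ as $K\to\infty$, by comparison with fixed test functions of large mass. Hence every $m>0$ is of the form $m(K)$.

Let $e(m)$ be the infimum of $\G(u)+\int Uu$ over $u\ge0$ of mass $m$. If $m(K)=m$, then $u_{U-K}$ is the unique function attaining $e(m)$, and $e(m')\ge e(m)+K(m'-m)$ for all $m'>0$. So $e$ is convex, and $K$ is a subgradient at $m$. Also $e(0+)=0$, whence
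\[
E(U)=\int_0^1e'(m)\,dm .
\]
Define $e_0,e_1$ in the same way from $U_0,U_1$.

Fix $m$ at which $e,e_0,e_1$ are differentiable. Put $K_i=e_i'(m)$ and $K=(1-t)K_0+tK_1$. The functions $u_i=u_{U_i-K_i}$ have mass $m$. By Proposition \ref{conc} and the arithmetic--geometric mean inequality,
\[
u_{U-K}((1-t)x+ty)\ge u_0(x)^{1-t}u_1(y)^t\quad\mbox{for all }x,y .
\]
The Pr\'ekopa--Leindler inequality gives $m(K)\ge m$. Subgradients are monotone, so $e'(m)\le K=(1-t)e_0'(m)+te_1'(m)$. Integrate over $m\in(0,1)$. \qed

\subsection{Proofs of the main theorems}

\noindent{\bf Proof of Theorem \ref{main}:} Suppose first that $\rho_0$ and $\rho_1$ are supported in a closed ball $B$. Fix $\delta>0$. The function $\pi\mapsto\G(\pi_t\star\eta_\delta)$ is continuous on the compact convex set of couplings. Let $\pi$ be a minimizer, and put
\[
f=\pi_t\star\eta_\delta,\qquad \varphi=\eta_\delta\star\big(Lf+F'(f)\big),\qquad U=-\varphi+{\rm dist}(\cdot,B).
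\]
Since $\varphi$ is bounded and Lipschitz, $U$ is confining and Lipschitz, with constant $M>0$ say. For any probability density $\rho$, convexity gives
\[
\G(\rho)\ge\G(\rho\star\eta_\delta)\ge\G(f)+\int\varphi\,d(\rho-\pi_t).
\]
As $\pi_t$ is supported in $B$, it follows that
\begin{equation}\label{low}
E(U)\ge\G(f)+\int U\,d\pi_t .
\end{equation}

Differentiating along segments issuing from $\pi$ shows that $\int\varphi\,d(\pi'_t-\pi_t)\ge0$ for every coupling $\pi'$. In other words, $\pi$ maximizes $\int U((1-t)x+ty)\,d\pi$. By Kantorovich duality \cite[Chapter 1]{Villani}, for each $\varepsilon>0$ there are $U_0,U_1\in C(B)$ satisfying (\ref{U}) on $B\times B$ and
\[
(1-t)\int U_0\rho_0+t\int U_1\rho_1\le\int U\,d\pi_t+\varepsilon .
\]
Replace $U_i$ by $x\mapsto\min_{x'\in B}\{U_i(x')+M|x-x'|\}$. The new functions are confining, are no larger than the old ones on $B$, and satisfy (\ref{U}) on all of $\R^n\times\R^n$. Proposition \ref{PL} then gives
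\[
E(U)\le(1-t)\G(\rho_0)+t\,\G(\rho_1)+\int U\,d\pi_t+\varepsilon .
\]
Together with (\ref{low}), this shows that $\G(\pi_t\star\eta_\delta)\le(1-t)\G(\rho_0)+t\,\G(\rho_1)$. Here $\pi$ depends on $\delta$. By lower semicontinuity, any narrow limit point as $\delta\to0$ satisfies (\ref{conv}).

In general, mollify $\rho_i$, cut it off smoothly far away, and normalize. This gives compactly supported $\rho_i^k\to\rho_i$ with $\limsup\G(\rho_i^k)\le\G(\rho_i)$. The corresponding couplings are tight, and we conclude by lower semicontinuity again. \qed

\noindent{\bf Proof of Theorem \ref{comp}:} For each $t$, let $\pi^t$ be given by Theorem \ref{main}. By (\ref{reg}) and (\ref{conv}),
\[
\int\frac{\xi(x+t(y-x))-\xi(x)}{t}\,d\pi^t\le\G(\rho_1)-\G(\rho_0).
\]
The couplings $\pi^t$ live on a fixed compact set. A limit point $\pi$ as $t\to0$ therefore satisfies
\[
\G(\rho_1)-\G(\rho_0)\ge\int\nabla\xi(x)\cdot(y-x)\,d\pi .
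\]
The other two energies are handled as in \cite{AGK}; that argument does not use optimality of the plan. Let $D^2=\int|x-y|^2d\pi$. Integrate Taylor's inequality for $V$ against $\pi$, and the one for $W$ against $\pi\otimes\pi$. Since $\nabla W$ is odd, we obtain
\begin{align*}
\int V(\rho_1-\rho_0)&\ge\int\nabla V(x)\cdot(y-x)\,d\pi+\frac\lambda2D^2,\\
\frac12\int\big[(W\star\rho_1)\rho_1-(W\star\rho_0)\rho_0\big]&\ge\int\nabla(W\star\rho_0)(x)\cdot(y-x)\,d\pi\\
&\qquad+\frac\nu2\big(D^2-|\bb(\rho_0)-\bb(\rho_1)|^2\big).
\end{align*}
The sum of the three inequalities is (\ref{tan}).

To get (\ref{CP}), use $D\ge W_2(\rho_0,\rho_1)$ and $-\nabla\psi(x)\cdot y\le c(y)+c^*(-\nabla\psi(x))$. In the stated equality case both sides of (\ref{CP}) vanish, because $c+c^*(\nabla c)=x\cdot\nabla c$.

Finally, take $\rho'=r^{-n}\rho_0(\cdot/r)$ in (\ref{reg}). Then $[\rho']_s^2=r^{-N}[\rho_0]_s^2$, and equality holds at $r=1$. Differentiating there gives (\ref{vir}). \qed

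\section{The General Sobolev Inequality of higher order}\label{s3}

In this section $V=W=0$. For a Young function $c$, let $\rho_c$ be the density attaining $E(c)$. By Lemma \ref{obs} and Proposition \ref{PL} it is regular, with chemical potential $-c$.

\begin{theorem}\label{GS}
For every Young function $c$ and every regular $\rho$,
\[
\frac{N+1}2[\rho]_s^2+\int(F+nP_F)(\rho)\,dx\le\int\rho\,c^*(-\nabla\xi)\,dx+E(c).
\]
Equality holds for $\rho=\rho_c$.
\end{theorem}

\proof Take $\rho_1=\rho_c$ in (\ref{CP}) and insert (\ref{vir}). \qed

Now let $F=0$, so that one may take $\xi=(-\Delta)^s\rho$ for $\rho\in C_c^\infty$.

\begin{corollary}\label{Lp}
Let $1<p<\infty$ and $1/p+1/q=1$. Let $\|\cdot\|$ be a norm of class $C^1$ away from $0$, with dual norm $\|\cdot\|_*$, and put $c=\|x\|^q/q$. Every regular $\rho$ satisfies
\[
[\rho]_s^{2+2/N}\le C\Big(\int\rho\,\|\nabla\xi\|_*^p\Big)^{1/p},\qquad
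C=\frac2N[\rho_c]_s^{2/N}\Big(\int\|x\|^q\rho_c\Big)^{1/q}.
\]
Equality holds for $\rho_c$ and for its translates and dilates.
\end{corollary}

\proof By (\ref{tan}), (\ref{vir}) and H\"older's inequality,
\[
\frac{N+1}2[\rho]_s^2-\frac12[\rho_1]_s^2\le\Big(\int\rho\,\|\nabla\xi\|_*^p\Big)^{1/p}\Big(\int\|y\|^q\rho_1\Big)^{1/q}.
\]
Let $\rho_1$ be the dilate of $\rho_c$ with $[\rho_1]_s=[\rho]_s$, whose dilation factor is $([\rho_c]_s/[\rho]_s)^{2/N}$. This gives the inequality. For $\rho=\rho_c$ we have $\|\nabla\xi\|_*^p=\|x\|^q$, and (\ref{vir}) reads $\int\|x\|^q\rho_c=\frac N2[\rho_c]_s^2$. So equality holds. Both sides transform in the same way under translations and dilations. \qed

For $p=2$ and the Euclidean norm, everything is explicit.

\begin{corollary}\label{L2}
Every regular $\rho$ satisfies
\[
[\rho]_s^{4+4/N}\le\frac{4n\,b^{2/N}}{N^2(N+4)}\int\rho\,|\nabla\xi|^2dx,\qquad
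b=\frac{4^{1+s}\,\Gamma(\frac n2+s)\,\Gamma(\frac n2+s+2)}{(N+4)\,\pi^{n/2}\,\Gamma(\frac n2)} .
\]
Equality holds for the probability density $\rho_*$ proportional to $(1-|x|^2)_+^{1+s}$.
\end{corollary}

\proof Let $u=(1-|x|^2)_+^{1+s}$. In the unit ball, Dyda's formula \cite{Dyda} (elementary when $s=1$) states that
\[
Lu=Q:=4^s\,\Gamma(2+s)\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2)}\Big(1-\frac Nn|x|^2\Big).
\]
Outside the ball we have $Lu\ge Q$. This is clear for $s=1$. For $s<1$, $Lu$ is continuous because $u\in C^{1,s}$. Outside the ball it equals $-C_{n,s}\int u(y)|x-y|^{-n-2s}dy$, which increases with $|x|$, while $Q$ decreases.

So $\rho_*=u/\int u$ is regular with chemical potential $Q/\int u$. It therefore equals $\rho_c$ for a multiple $c$ of $|x|^2$. By scaling, the equilibrium for any other multiple is a dilate of $\rho_*$. Beta integrals give
\[
\int u=\frac{\pi^{n/2}\,\Gamma(2+s)}{\Gamma(\frac n2+s+2)},\qquad\int|x|^2\rho_*=\frac n{N+4},\qquad[\rho_*]_s^2=b .
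\]
The expression for $C$ in Corollary \ref{Lp} is invariant under dilations of $\rho_c$, and the result follows. \qed

\section{The General Logarithmic Sobolev Inequality}\label{s4}

\begin{theorem}\label{LSI}
Let $\rho_0,\rho_1$ be as in Theorem \ref{comp}. Assume $\lambda+\nu>0$, and let $\sigma\ge1/(\lambda+\nu)$. Then
\[
\HH_V(\rho_0|\rho_1)+\frac12\Big(\lambda+\nu-\frac1\sigma\Big)W_2^2(\rho_0,\rho_1)-\frac\nu2|\bb(\rho_0)-\bb(\rho_1)|^2\le\frac\sigma2I_2(\rho_0).
\]
In particular, if $\lambda>0$ and $W$ is convex, then $\HH_V(\rho_0|\rho_1)\le\frac1{2\lambda}I_2(\rho_0)$.
\end{theorem}

\proof The right side of (\ref{tan}) is at most $\frac\sigma2I_2(\rho_0)+\frac1{2\sigma}\int|x-y|^2d\pi$. For the last assertion take $\nu=0$ and $\sigma=1/\lambda$. \qed

When $W=0$, the equilibrium has compact support and may be taken as $\rho_1$.

The transport inequality needs no regularity. We consider two situations, each with a class ${\cal C}$ of measures and a rate $\mu$.
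\begin{itemize}
\item[(A)] $\lambda>0$ and $W$ is convex. Here ${\cal C}={\cal P}_2$ and $\mu=\lambda$.
\item[(B)] $V=\lambda|x|^2/2$, with $\lambda,\nu\ge0$ and $\lambda+\nu>0$. Here ${\cal C}=\{\rho\in{\cal P}_2:\bb(\rho)=0\}$ and $\mu=\lambda+\nu$.
\end{itemize}
In both cases $\HH_V$ is bounded below and narrowly lower semicontinuous, and it controls the second moment on ${\cal C}$. So it has a minimizer $\rho_V\in{\cal C}$.

Let $\rho_0,\rho_1\in{\cal C}$ have finite energy, let $\pi$ be given by Theorem \ref{main}, and put $D^2=\int|x-y|^2d\pi$. Integrating the convexity inequalities for $V$ and $W$ against $\pi$ and $\pi\otimes\pi$, we find that $\pi_t\in{\cal C}$ and
\begin{equation}\label{mu}
\HH_V(\pi_t)\le(1-t)\HH_V(\rho_0)+t\,\HH_V(\rho_1)-\frac\mu2t(1-t)D^2,\qquad W_2(\rho_0,\pi_t)\le tD .
\end{equation}

\begin{corollary}\label{Tal}{\rm (Talagrand inequality)}
In cases (A) and (B), every $\rho\in{\cal C}$ satisfies
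\[
\frac\mu2W_2^2(\rho,\rho_V)\le\HH_V(\rho|\rho_V).
\]
In particular $\rho_V$ is unique. If $W=0$, then also $\frac12[\rho-\rho_V]_s^2\le\HH_V(\rho|\rho_V)$.
\end{corollary}

\proof Take $\rho_0=\rho_V$ and $\rho_1=\rho$ in (\ref{mu}). Use $\HH_V(\pi_t)\ge\HH_V(\rho_V)$ and $D\ge W_2(\rho,\rho_V)$, divide by $t$, and let $t\to0$. For the last claim, argue in the same way along $(1-t)\rho_V+t\rho$. \qed

The constant $\lambda$ is optimal in both inequalities. For $V=\lambda|x|^2/2$ and $W=0$, a translate of $\rho_V$ by $a$ has relative energy $\lambda|a|^2/2$, distance $|a|$ from $\rho_V$, and entropy production $\lambda^2|a|^2$.

\section{Trends to equilibrium}\label{s5}

The gradient flow of $\HH_V$ is
\[
\partial_t\rho={\rm div}\,\big\{\rho\,\nabla\big((-\Delta)^s\rho+F'(\rho)+V+W\star\rho\big)\big\}.
\]
We understand it through the scheme of Jordan, Kinderlehrer and Otto \cite{JKO}. Given $\tau>0$ and $\rho^0\in{\cal P}_2$ of finite energy, let $\rho^{k+1}$ be any minimizer over ${\cal P}_2$ of
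\[
\HH_V(\rho)+\frac1{2\tau}W_2^2(\rho,\rho^k).
\]
A {\it minimizing movement} is a curve $\rho(t)$ which is, for every $t$, the narrow limit of $\rho^{\lceil t/\tau\rceil}$ along a fixed sequence $\tau\to0$. Such curves exist by \cite[Chapter 2]{AGS}. For $F=V=W=0$ they are weak solutions of (\ref{TF}); see \cite{MMS} for $s=1$ and \cite{Lisini} in general.

\begin{theorem}\label{trend}
In cases (A) and (B), let $\rho^0\in{\cal C}$ have finite energy. Then
\begin{equation}\label{step}
\HH_V(\rho^{k+1}|\rho_V)\le(1+\mu\tau)^{-2}\,\HH_V(\rho^k|\rho_V).
\end{equation}
Consequently, every minimizing movement satisfies
\[
\frac\mu2W_2^2(\rho(t),\rho_V)\le\HH_V(\rho(t)|\rho_V)\le e^{-2\mu t}\,\HH_V(\rho^0|\rho_V).
\]
\end{theorem}

\proof The scheme stays in ${\cal C}$. Indeed, in case (B), centring a competitor with non-zero barycentre strictly lowers the functional. Write $h_k=\HH_V(\rho^k|\rho_V)$ and $d=W_2(\rho^k,\rho^{k+1})$.

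First use as competitor the measure $\pi_\theta$ of (\ref{mu}) between $\rho^k$ and $\rho_V$, with $\theta=\mu\tau/(1+\mu\tau)$. The terms in $D^2$ cancel:
\begin{equation}\label{one}
h_{k+1}+\frac{d^2}{2\tau}\le(1-\theta)h_k-\frac\mu2\theta(1-\theta)D^2+\frac{\theta^2D^2}{2\tau}=\frac{h_k}{1+\mu\tau}.
\end{equation}
Next use $\pi_\theta$ between $\rho^{k+1}$ and $\rho_V$, with $\theta$ small. Its distance from $\rho^k$ is at most $d+\theta D$. With $\mu_\theta=\mu(1-\theta)-\theta/\tau>0$, minimality gives
\[
h_{k+1}\le\frac{dD}\tau-\frac{\mu_\theta}2D^2\le\frac{d^2}{2\mu_\theta\tau^2}.
\]
Letting $\theta\to0$, we obtain $d^2/2\tau\ge\mu\tau h_{k+1}$. With (\ref{one}), this is (\ref{step}). The rest follows from lower semicontinuity and Corollary \ref{Tal}. \qed

We return to (\ref{TF}), which has no confinement. Take $F=W=0$ and $V=\lambda|x|^2/2$ with $\lambda=1/(N+2)$. Then $\rho_V$ is a dilate of $\rho_*$, and
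\[
{\cal B}(t,x)=R(t)^{-n}\rho_V\big(x/R(t)\big),\qquad R(t)=(1+t)^{1/(N+2)},
\]
is the self-similar solution of \cite{SV}. For $s=1$, the next statement recovers the rate of \cite{MMS}, from which we also take the rescaling of the scheme.

\begin{corollary}\label{self}
Let $n\ge1$ and $0<s\le1$. Let $\rho(t)$ be a minimizing movement for (\ref{TF}) with $\rho^0\in{\cal P}_2\cap H^s$, and put $h=\HH_V(\rho^0|\rho_V)$. Then
\[
[\rho(t)-{\cal B}(t)]_s\le\frac{\sqrt{2h}}{(1+t)^{1/2}},\qquad
\|\rho(t)-{\cal B}(t)\|_{L^1}\le\frac{C(n,s)\sqrt h}{(1+t)^{1/(n+2+2s)}} .
\]
Both exponents are optimal.
\end{corollary}

\proof Let $S_R$ denote push-forward by $x\mapsto Rx$. Define an increasing sequence by
\[
R_0=1,\qquad R_{k+1}^{N+1}(R_{k+1}-R_k)=\lambda\tau,
\]
and write $\rho^k=S_{R_k}\sigma^k$. With $R=R_k$ and $R'=R_{k+1}$, we have $[S_{R'}\sigma]_s^2=R'^{\,-N}[\sigma]_s^2$ and
\[
W_2^2(S_{R'}\sigma,S_R\sigma^k)=RR'\,W_2^2(\sigma,\sigma^k)+R'(R'-R)\int|x|^2\sigma+{\rm const},
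\]
where the constant does not depend on $\sigma$. Hence $\sigma^{k+1}$ is obtained from $\sigma^k$ by one step of the scheme for $\HH_V$, of size $\tau_k=\tau/(RR'^{\,N+1})$. Since $1+\lambda\tau_k=R_{k+1}/R_k$, (\ref{step}) gives
\[
\HH_V(\sigma^k|\rho_V)\le h/R_k^2 .
\]
The $R_k$ form the implicit Euler scheme for $\dot R=\lambda R^{-N-1}$, so $R_{\lceil t/\tau\rceil}\to R(t)$. Thus $\sigma=S_{1/R(t)}\rho(t)$ satisfies $\HH_V(\sigma|\rho_V)\le h/R(t)^2$.

Put $f=\sigma-\rho_V$. By Corollary \ref{Tal},
\[
[f]_s\le\frac{\sqrt{2h}}{R(t)},\qquad W_2(\sigma,\rho_V)\le\frac{\sqrt{2h/\lambda}}{R(t)} .
\]
Scaling back gives the first estimate. Next, $|\hat f(\zeta)|\le C|\zeta|\,W_2(\sigma,\rho_V)$, so splitting frequencies at $|\zeta|=1$ gives $\|f\|_2\le C\sqrt h/R(t)$. As $\int f=0$ and $f^-$ vanishes outside the compact support of $\rho_V$, we have $\|f\|_1=2\int f^-\le C\|f\|_2$. This is the second estimate.

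Taking $h=0$ shows that ${\cal B}$ is a minimizing movement, hence so is each translate ${\cal B}(t,\cdot-a)$. For $a\neq0$ and large $t$, this translate differs from ${\cal B}(t)$ by exactly the stated orders. \qed

\section{The Energy--Entropy production Duality Formula}\label{s6}

Let $V=W=0$ again. As in \cite{AGK,CNV}, the equilibrium solves two dual problems. Here the concavity principle also describes its shape.

\begin{proposition}
For every Young function $c$,
\begin{multline*}
\max_{\rho_1}\Big\{-\G(\rho_1)-\int c\,\rho_1\Big\}\\
=\min_{\rho\ {\rm regular}}\Big\{\int\rho\,c^*(-\nabla\xi)-\frac{N+1}2[\rho]_s^2-\int(F+nP_F)(\rho)\Big\},
\end{multline*}
where $\rho_1$ ranges over probability densities. Both extrema are attained at $\rho_c$. Furthermore:
\begin{enumerate}
\item $\rho_c$ is the only regular density with $\rho\,\nabla(\xi+c)=0$.
\item The set $\{\rho_c>0\}$ is convex, and $\rho_c^{1/(1+2s)}$ is concave on it.
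\end{enumerate}
\end{proposition}

\proof The identity is Theorem \ref{GS}. If $\rho$ is regular and $\rho\nabla(\xi+c)=0$, then the right side of (\ref{CP}) vanishes for $\rho_0=\rho$. Taking $\rho_1=\rho_c$ shows that $\rho$ attains $E(c)$, so $\rho=\rho_c$. For the last assertion, recall that $\rho_c=u_{c-K}$ for some $K$, and apply Proposition \ref{conc} with $U_0=U_1=U=c-K$. \qed

\end{document}
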